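\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title[Split primes below the Riemann hypothesis bound]{Split primes below the Riemann hypothesis bound in every ideal class, for almost all discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

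\begin{abstract}
Let $p(D,\mc C)$ be the least norm of a split prime in an ideal class $\mc C$ of $\Q(\sqrt{-D})$. The Riemann hypothesis for class group $L$-functions gives $p(D,\mc C)\ll(h\log D)^2$. For all but $O(X^{1-\delta})$ squarefree $D\equiv3\pmod4$ up to $X$, we show that every class satisfies $p(D,\mc C)\le4c+D^{1-\delta}$, where $(a,b,c)$ is its reduced form. For these $D$, the maximum of $p(D,\mc C)$ is asymptotic to $D/4$ or to $D$, according as $D\equiv3$ or $7\pmod 8$. The proof uses the recently announced Riemann hypothesis for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Linnik's theorem bounds the least prime in an arithmetic progression by a fixed power of the modulus. It has an analogue for ideal classes. Let $D>3$ be squarefree with $D\equiv3\pmod4$, let $h$ be the class number of $\Q(\sqrt{-D})$, and let $p(D,\mc C)$ be the least norm of a split prime ideal in the class $\mc C$. Then
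\begin{equation}\label{linnik}
p(D,\mc C)\ll D^L
\end{equation}
with $L$ absolute, a result which goes back to Fogels and Weiss. Thorner and Zaman \cite{TZ} obtained $L=694$, and Zaman \cite{Za} obtained $L=455$. Gaudet \cite{Ga} proved \eqref{linnik} for prime $D$ by a sieve method. Ditchen \cite{Di} showed that $L=20/3+\eps$ is admissible for almost all $D$.

The position changed in late 2026. Alp\"oge announced a proof of the Riemann hypothesis for Dirichlet $L$-functions, with a Lean formalization (see the account in \cite[\S1]{So}). Extensions to number fields followed in the preprints \cite{Li,ERH}. The Riemann hypothesis for class group $L$-functions is known \cite{Sa} to give
\begin{equation}\label{grh}
p(D,\mc C)\ll(h\log D)^2,
\end{equation}
so we regard \eqref{grh} as the present record. Its right-hand side is typically of order $D(\log D)^2$, and is always $\gg D(\log D/\log\log D)^2$.

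In this article we go below \eqref{grh} in all classes at once, outside a sparse set of discriminants. Let $as^2+bst+ct^2$, with $|b|\le a\le c$, be the reduced form attached to $\mc C$. Put $\kappa=2$ if $a$ is odd and $c$ is even, and $\kappa=1$ otherwise.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ such that, for all but $O(X^{1-\delta})$ of the squarefree $D\equiv3\pmod4$ up to $X$, every ideal class $\mc C$ of $\Q(\sqrt{-D})$ satisfies
\[
p(D,\mc C)\le\kappa^2c+D^{1-\delta}.
\]
\end{theorem}

Since $c\asymp D/a$, this saves a power of $D$ over \eqref{grh} in all but $O(D^{\delta+\eps})$ classes. It also determines the worst case asymptotically.

\begin{corollary}\label{cor}
For the same $D$, and in particular for almost all primes $D\equiv3\pmod4$,
\[
\max_{\mc C}p(D,\mc C)=\begin{cases}D/4+O(D^{1-\delta})&\text{if }D\equiv3\pmod8,\\ D+O(D^{1-\delta})&\text{if }D\equiv7\pmod8.\end{cases}
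\]
\end{corollary}

\begin{remarks}
We use one recent result: \emph{no Dirichlet $L$-function has a zero with real part greater than $1/2$}. This is Alp\"oge's announced theorem, and it is also contained in \cite[Theorem 1.1 and Corollary 21.9]{ERH}. We have not checked those proofs. A reader who prefers may take our results as conditional on this statement.

We do not remove the exceptional set. For the exceptional $D$ we add nothing to \eqref{grh}. A bound $p(D,\mc C)\ll D$ for every $D$ would produce primes $(u^2+Dv^2)/4$ with $v$ bounded, a problem of the same kind as Landau's on $n^2+1$. Our $\delta$ is small, and we do not compute it.
\end{remarks}

\section{Statement of results}

Let $X$ be large, and let $\mc D$ be the set of squarefree $D\equiv3\pmod 4$ in $(X,2X]$. We use four absolute constants $\vartheta,\sigma,\eta,\delta>0$, each sufficiently small in terms of those before it. Put
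\[
H=X^{1/2},\qquad x=X^{1-\delta}.
\]
``Almost all $D$'' means all but $O(X^{1-\delta})$ elements of $\mc D$. We call a class, or its reduced form, \emph{cuspidal} if $a\le H^{1-\eta}$, and \emph{central} otherwise.

\begin{theorem}\label{cusp}
For almost all $D$, every cuspidal class satisfies $p(D,\mc C)\le\kappa^2c+O(x)$.
\end{theorem}

\begin{theorem}\label{central}
For almost all $D$, every central class contains at least $x/(15h\log x)$ split primes with norm in $(x/2,x]$.
\end{theorem}

Theorem \ref{main} follows on summing over dyadic $X$ and decreasing $\delta$. For Corollary \ref{cor}, consider the principal form $(1,1,(D+1)/4)$. A prime value has $t\ne0$, and is at least $Dt^2/4$. If $D\equiv7\pmod8$, an odd value has $t$ even. This gives the lower bounds. The upper bounds hold because $c\le(D+1)/4$ in every class, and $c$ is odd when $D\equiv3\pmod8$.

\section{Outline of the arguments}

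There are about $H^3$ reduced forms with $D\in\mc D$, and each has about $x/H$ values up to $x$. A second moment with full square-root cancellation leaves $H^4/x>X$ possible exceptions, more than one for each discriminant. It does suffice for the cuspidal forms, which are fewer. That case is a variant of the classical treatment of the exceptional set for sums of a prime and a square.

For central classes we use Harman's sieve \cite{Ha}. As in \cite{Ga}, we compare one class with the average over all classes. Two new estimates are needed.

The first treats products $dm$ with $d$ between about $x^{3/8}$ and $x^{1/2-\sigma}$. We compose $\mc C$ with an ideal of norm $d$, and take a \emph{fourth} moment over all forms at the shorter length $x/d$. Averaging over coefficients is the theme of \cite{BST,SS}. Here we need a smaller exceptional set than a second moment can give.

The second treats products of two primes close to $\sqrt x$. They enter with the wrong sign and lie beyond the level of distribution. We reduce them to Weyl sums for roots of quadratic congruences, and apply Cauchy's inequality to Poincar\'e series, following Duke, Friedlander and Iwaniec \cite{DFI}. Our series are on the Jacobi group (compare \cite{GKZ}), so that all forms with the same $a$ can be treated together. We then use Iwaniec's device \cite{Iw} of raising the level by an auxiliary prime. This leaves a bilinear form in Sali\'e sums, which we bound through the additive energy of modular square roots, an idea used in \cite{DKSZ}.

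\section{Preliminaries}

We write $\e(u)=e^{2\pi iu}$, and $\wh\alpha(\theta)=\sum_n\alpha(n)\e(n\theta)$ for a sequence $\alpha$. The Ramanujan sum is $c_q(n)$, and $n\sim N$ means $N<n\le2N$. The number $\eps>0$ is arbitrarily small and may change from line to line. A quantity is \emph{negligible} if it is $O(X^{-A})$ for every $A$.

\subsection{Forms and ideals}

An ideal is \emph{primitive} if no rational integer greater than $1$ divides it. Let $r_{\mc C}(n)$ count the primitive ideals of norm $n$ in $\mc C$. If $Q$ is a form attached to $\mc C$, this is the number of pairs $\pm v$ of primitive vectors $v=(s,t)$ with $Q(v)=n$.

The function $\varrho=\sum_{\mc C}r_{\mc C}$ is multiplicative, with $\varrho(n)\le\tau(n)$ and $\varrho(p)=1+\chi_D(p)$, where $\chi_D=(\frac{-D}{\cdot})$. Also $\varrho(n)$ is the number of zeros of $Q$ in $\mathbf P^1(\Z/n\Z)$. There are $O(H^{1-\eta+\eps})$ cuspidal classes for each $D$.

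A plane lattice of determinant $d$ has $O(1+|\Omega|/d)$ primitive vectors in a symmetric convex set $\Omega$. Hence
\begin{equation}\label{triv}
\sum_{n\le y}r_{\mc C}(n)\ll1+y/H.
\end{equation}

\subsection{Consequences of the Riemann hypothesis}

The following facts are standard (see \cite[Chapter 5]{IK}). For $\chi$ modulo $q$, and $q,|\xi|\le X^{10}$,
\begin{equation}\label{pnt}
\sum_{p\le y}\chi(p)p^{-i\xi}\log p=1_{\chi=\chi_0}\frac{y^{1-i\xi}}{1-i\xi}+O(y^{1/2}\log^2Xy).
\end{equation}
In the same range, $L(s,\chi)^{\pm1}$ and $L'/L(s,\chi)$ are $O(X^\eps)$ at $s=\frac12+\eps+i\xi$. Further, $h=H^{1+o(1)}$, and for $z\ge X^\eps$ and large $X$,
\begin{equation}\label{euler}
\prod_{p<z}(1-\chi_D(p)/p)\asymp L(1,\chi_D)^{-1}\asymp H/h.
\end{equation}

Let $\Lambda'$ be the restriction of $\Lambda$ to primes. We use Heath-Brown's approximation $\Lambda_R=\sum_{q\le R}\mu(q)c_q/\varphi(q)$.

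\begin{lemma}\label{primes}
Let $W$ be a fixed smooth function supported in $[\frac14,4]$, let $H\le y\le X^2$, and put $\alpha(n)=W(n/y)(\Lambda'-\Lambda_R)(n)$. If $R\le y^{1/2}$ and $1\le d\le X^{-\eps}y/R$, then
\[
\int_{\|d\theta\|\le1/2R}|\wh\alpha(\theta)|^2\,d\theta\ll X^\eps y/R.
\]
\end{lemma}

\begin{proof}
By Parseval, replacing $\Lambda'$ by $\Lambda$ costs $O(X^\eps y^{1/2})$. Write $\theta=j/q+\beta$ with $q\mid d$, $(j,q)=1$ and $|\beta|\le1/2dR$. Every other fraction of denominator at most $R$ is at distance at least $1/2dR$ from $\theta$. Put
\begin{equation}\label{mellin}
\mc W_\beta(s)=\int W(u/y)\e(\beta u)u^{s-1}\,du.
\end{equation}
Apply Poisson summation to $\Lambda_R$, and expand the sum with $\Lambda$ in characters. This gives
\[
\wh\alpha(\theta)=1_{q>R}\frac{\mu(q)}{\varphi(q)}\mc W_\beta(1)+\frac1{\varphi(q)}\sum_{\chi\bmod q}\tau(\bar\chi)\chi(j)E_\chi(\beta)+O(X^\eps),
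\]
where $\tau(\bar\chi)$ is the Gauss sum and $E_\chi(\beta)=\frac{-1}{2\pi i}\int_{(1/2+\eps)}\frac{L'}L(s,\chi)\mc W_\beta(s)\,ds$.

The first term contributes $\ll\sum_{q\mid d,\,q>R}y/\varphi(q)$. In $E_\chi$ we may truncate at $|\Im s|\le X^\eps y/dR$. Plancherel's theorem, first for the Fourier and then for the Mellin transform, gives $\int|E_\chi|^2d\beta\ll X^\eps y/dR$. We finish by orthogonality in $j$ and summation over $q\mid d$.
\end{proof}

By a \emph{sifted weight} with parameters $M\in[H,X]$ and $w\in[H^\eta,X]$ we mean a sequence $\alpha(m)=W(m/M)\psi(m)$ of the following kind. The function $W$ is supported in $[\frac14,4]$ and takes values in $[0,1]$. The function $\psi$ is completely multiplicative with $\psi(p)=\psi_0(p/w)$, where $\psi_0$ rises from $0$ to $1$ on $[1,1+H^{-\eta}]$ and is constant on either side. The $k$th derivatives of $W$ and $\psi_0$ are $O_k(H^{k\eta})$.

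In the next lemma and in Section \ref{sec:II}, $A\lesssim B$ means $A\ll H^{O(\eta)}B$, with an absolute constant in the exponent.

\begin{lemma}\label{rough}
Let $\alpha$ be a sifted weight and put $Z=H^{2\eta}$. There are real smooth functions $\gamma_q$, supported in $[M/4,4M]$ and satisfying $\gamma_q^{(k)}\ll_k q^{-1}Z^{k+2}M^{-k}$, with the following property. For $L\le M^{1/4}$, the sequence $\alpha^\flat=\alpha-\sum_{q\le L}\gamma_qc_q$ satisfies
\[
\alpha^\flat(m)\lesssim1,\qquad\int_0^1|\wh{\alpha^\flat}|^4\lesssim M^3/L^2.
\]
\end{lemma}

\begin{proof}
Let $F(s,\chi)=\sum\psi(m)\chi(m)m^{-s}$. By \eqref{pnt} and partial summation, $F$ continues to $\Re s\ge\frac12+\eps$, and for $|\Im s|\le X^{10}$,
\[
-\frac{F'}F(s,\chi)=\frac{1_{\chi=\chi_0}}{s-1}\int u^{1-s}\,d\psi_0(u/w)+O(1).
\]
The integral is negligible for $|\Im s|\ge Z$. So $F\ll1$ unless $\chi=\chi_0$ and $|\Im s|<Z$.

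Write $\theta=j/q+\beta$ with $(j,q)=1$, $q\le M^{1/2}$ and $|\beta|\le1/qM^{1/2}$. Sorting $m$ by $l=(m,q)$, and using \eqref{mellin} with $y=M$, we get
\[
\wh\alpha(\theta)=\sum_{l\mid q}\frac{\psi(l)}{\varphi(q/l)}\sum_{\chi\bmod q/l}\frac{\tau(\bar\chi)\chi(j)}{2\pi i}\int_{(2)}F(s,\chi)l^{-s}\mc W_\beta(s)\,ds.
\]
The integrand is negligible for $|\Im s|>Z(1+|\beta|M)$. Move the contour to $\Re s=\frac12+\eps$. For $\chi=\chi_0$, make a rectangular detour $\mc K$ out to $\Re s=1+1/\log X$ between the heights $\pm Z$. By Cauchy's inequality and Plancherel, the parts on $\Re s=\frac12+\eps$ contribute $\lesssim(qM(1+|\beta|M))^{1/2}\ll M^{3/4}$. The detours contribute $\int\gamma_q(u)\e(\beta u)\,du$, where
\[
\gamma_q(u)=W(u/M)\sum_{l\mid q}\frac{\psi(l)\mu(q/l)}{\varphi(q/l)}\frac1{2\pi i}\int_{\mc K}F(s,\chi_0)l^{-s}u^{s-1}\,ds.
\]
On $\mc K$ we have $F\ll\log X$ and $l^{-s}u^{s-1}\ll1/l$. This gives the bounds for $\gamma_q$, and hence for $\alpha^\flat(m)$.

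By Poisson summation,
\[
\wh{\alpha^\flat}(\theta)=1_{q>L}\int\gamma_q(u)\e(\beta u)\,du+O(H^{O(\eta)}M^{3/4}).
\]
Therefore $\int|\wh{\alpha^\flat}|^4\lesssim\sum_{q>L}M^3q^{-3}+M^{3/2}\int|\wh{\alpha^\flat}|^2\lesssim M^3/L^2$.
\end{proof}

\section{The congruence sums}

The argument here is the familiar one for binary forms; compare \cite{Da}. Give $\R^2$ the norm $\|(s,t)\|=\max(|s|/S,|t|/T)$, and let $\Omega$ be a convex subset of the unit ball. If $\mc L$ is a lattice with minimum $\lambda$, then
\begin{equation}\label{lattice}
\#(\Omega\cap\mc L\setminus\{0\})=|\Omega|/\det\mc L+O(\min(\lambda^{-1},\lambda^{-2})).
\end{equation}
Let $Q$ be a positive form of discriminant $-D$. A zero $\nu$ of $Q$ in $\mathbf P^1(\Z/d\Z)$ defines a lattice $\mc L_\nu\subset\Z^2$ of index $d$, whose minimum we call $\lambda(\nu)$. Put $g(d)=\varrho(d)/|\mathbf P^1(\Z/d\Z)|$.

\begin{lemma}\label{typeI}
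Suppose that $R$, $S^{\pm1}$, $T^{\pm1}$ and the coefficients of $Q$ are $X^{O(1)}$. The number of primitive $v\in\Omega$ with $d\mid Q(v)$ is $g(d)|\Omega|/\zeta(2)+O(X^\eps\sum_\nu\lambda(\nu)^{-1})$ for $d\le R$, and
\begin{equation}\label{minima}
\sum_{d\le R}\sum_\nu\lambda(\nu)^{-1}\ll X^\eps\big((RST)^{1/2}+S+T\big).
\end{equation}
\end{lemma}

\begin{proof}
Each such $v$ lies in exactly one $\mc L_\nu$. The lattice $\mc L_\nu\cap l\Z^2$ has index $dl^2/(d,l)$, and is contained in $\frac l{(d,l)}\mc L_\nu$. M\"obius inversion in $l$ and \eqref{lattice} give the first claim.

A shortest vector $v$ of $\mc L_\nu$ has $\|v\|\ll(R/ST)^{1/2}$ and $d\mid Q(v)\ne0$. So each $v$ arises from $O(X^\eps)$ pairs $(d,\nu)$. There are $O(\lambda^2ST+\lambda S+\lambda T)$ nonzero $v$ with $\|v\|\le\lambda$, and \eqref{minima} follows by dyadic summation.
\end{proof}

For a reduced form, the ellipse $Q\le y$ lies in a box with $S\asymp(y/a)^{1/2}$ and $T\asymp(ya)^{1/2}/H$. Hence
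\begin{equation}\label{level}
\sum_{d\le R}\max_{u\le y}\Big|\sum_{n\le u,\ d\mid n}r_{\mc C}(n)-\frac{6g(d)u}{\pi\sqrt D}\Big|\ll X^\eps\big((Ry/H)^{1/2}+(y/a)^{1/2}\big).
\end{equation}
Averaging over classes gives the same bound for $\varrho/h$ in place of $r_{\mc C}$, with $H$ in place of $a$.

\section{The cuspidal case: proof of Theorem \ref{cusp}}

Fix $\kappa$ and a range $a\sim A\le H^{1-\eta}$. Put $S=(x/A)^{1/2}$. Let $\mc V$ be the set of primitive $(s,t)$ with $s\sim S$ and with $t$ as follows.
\begin{enumerate}
\item[(i)] If $A\le H^{1/4}$, take $t=T=\kappa$, and put $R=H^{3/4}$.
\item[(ii)] If $A>H^{1/4}$, take $t\sim T=(xA/X)^{1/2}$, and put $R=H^{1-\eta/2}$.
\end{enumerate}
Put $B=AS/T$, $C=x/T^2+X/A$ and $Y=CT^2\ge x$. In both cases $R$ is smaller than $B$, and than $|\mc V|\asymp ST$, by a power of $X$.

Each reduced form $Q_0$ under consideration has $\gg B/A$ translates $Q(s,t)=Q_0(s+jt,t)$ with $1\le j\le S/T$. Their coefficients are positive and are $O(A),O(B),O(C)$. Their values on $\mc V$ lie between $x$ and $O(Y)$, and are at most $\kappa^2c+O(x)$, where $c$ is the last coefficient of $Q_0$.

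\subsection{The main term}

We claim that each translate satisfies
\begin{equation}\label{cuspmain}
\sum_{v\in\mc V}\Lambda_R(Q(v))\gg X^{-\eps}|\mc V|.
\end{equation}
Write $c_q(n)=\sum_{d\mid(q,n)}d\mu(q/d)$. Count $s$ in residue classes in case (i), and use Lemma \ref{typeI} in case (ii). Up to an error which saves a power of $X$, the sum is
\[
|\mc V|\sum_{q\le R}\frac{\mu(q)}{\varphi(q)}\prod_{p\mid q}(pg_Q(p)-1),
\]
where $g_Q(p)$ is the local density of the condition $p\mid Q(v)$. We have $g_Q(p)\le\min(2/p,2/3)$, by the choice of $\kappa$ when $p=2$. Also $pg_Q(p)-1=\chi_D(p)+O(1/p)$ for $p\nmid2a$.

Thus the Dirichlet series of the summand is $L(1+s,\chi_D)^{-1}$ times a function which is $O(X^\eps)$ for $\Re s\ge-\frac12+\eps$. So the sum over $q$ is within $O(X^\eps R^{-1/2})$ of $\prod_p(1-g_Q(p))(1-1/p)^{-1}\gg X^{-\eps}$. This proves \eqref{cuspmain}.

\subsection{The variance}

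Let $\alpha$ be a sum of $O(\log X)$ sequences as in Lemma \ref{primes}, with $x\ll y\ll Y$, which equals $\Lambda'-\Lambda_R$ on the range of values above. Put $f(Q)=\sum_{v\in\mc V}\alpha(Q(v))$.

Majorize the box of coefficients by a nonnegative function whose Fourier transform is supported in the dual box. Using $2|z_1z_2|\le|z_1|^2+|z_2|^2$ and symmetry, we get
\[
\sum_Q|f(Q)|^2\ll ABC\sum_{v_1,v_2\in\mc V}\iint|\wh\alpha(\theta_1)|^2\,d\theta_1d\theta_2.
\]
The integral is over those $\theta_1,\theta_2\in\R/\Z$ for which $\Theta=\theta_1(s_1^2,s_1t_1,t_1^2)-\theta_2(s_2^2,s_2t_2,t_2^2)$ has its coordinates within $1/A$, $1/B$, $1/C$ of integers.

Given $\theta_1$, the admissible $\theta_2$ have measure $O(1/Y)$. Indeed, by the third condition the difference of two of them is $j/t_2^2+O(1/Y)$. The second condition leaves $O(1+T/B)$ choices of $j$ modulo $t_2$. For each, the first leaves $O(1+T/A)$ choices modulo $t_2^2$. Both numbers are bounded.

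If $v_1\ne v_2$, put $d=s_1t_2-s_2t_1$, so that $0<|d|\ll ST$. The combinations $t_2\Theta_2-s_2\Theta_3$ and $t_2\Theta_1-s_2\Theta_2$ show that
\[
\|d\theta_1t_1\|\ll T/B,\qquad\|d\theta_1s_1\|\ll T/A.
\]
Hence $d\theta_1=j/t_1+O(1/B)$ with $\|js_1/t_1\|\ll T/A$. In case (ii) we have $T^2=o(A)$, so $t_1\mid j$. In both cases, therefore, $\|2d\theta_1\|\ll1/B$. Since $STR$ is smaller than $x$ by a power of $X$, Lemma \ref{primes} applies. With Parseval for the terms $v_1=v_2$, we obtain
\[
\sum_Q|f(Q)|^2\ll X^\eps ABC\,|\mc V|^2/R.
\]

If the class of $Q_0$ violates Theorem \ref{cusp}, then \eqref{cuspmain} gives $|f(Q)|\gg X^{-\eps}|\mc V|$ for all its translates. So there are $O(X^\eps A^2C/R)$ such classes. This is $O(X^{1+\eps}H^{-1/4})$ in case (i), and $O(X^{1+\eps}H^{-\eta/2})$ in case (ii). \qed

\section{The central case: proof of Theorem \ref{central}}

Let $\mc A=(r_{\mc C}(n))$ and $\mc B=(\varrho(n)/h)$, both restricted to $x/2<n\le x$. Let $S(\mc A_d,w)$ be the sum of the terms of $\mc A$ with $n=dm$ and $m$ free of primes less than $w$. Put
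\[
N_1=x^{3/8+\sigma},\qquad N_2=x^{1/2-\sigma},\qquad z=N_2/N_1,\qquad z_0=x^{\sigma^2}.
\]
We deduce the theorem from two propositions, which are proved in the remaining sections.

\begin{proposition}\label{typeII}
For almost all $D$ and every central class,
\[
\sum_{N_1\le d\le N_2}\ \max_{z_0\le w\le\sqrt x}|S(\mc A_d,w)-S(\mc B_d,w)|\ll xH^{-1-\eta/2},
\]
where $d$ runs over squarefree integers free of primes less than $z_0$.
\end{proposition}

\begin{proposition}\label{P2}
For almost all $D$ and every central class,
\[
\sum_{N_2\le p<\sqrt x}S(\mc A_p,p)\ll\frac{\sigma x}{h\log x}.
\]
For large $X$, the implied constant does not depend on $\sigma,\eta,\delta$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{central}]
Call an expression in $\mc A$ \emph{regular} if it changes by $O(\sigma x/h\log x)$ when $\mc A$ is replaced by $\mc B$. Below, $d$ is always squarefree and free of primes less than $z_0$.

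Any sum of terms $\pm S(\mc A_d,z_0)$ over distinct $d<N_1$ is regular. To see this, apply the fundamental lemma \cite[Chapter 6]{FI} with level $x^{1/10}$. The remainders are covered by \eqref{level}, and the main terms for $\mc A$ and $\mc B$ agree. By \eqref{euler} and $\sum_dg(d)\ll\sigma^{-4}$, the error is $\ll\sigma^{-6}\exp(-1/10\sigma^2)\,x/h\log x$.

Next, any sum of terms $S(\mc A_d,z)$ over distinct $d<N_1$ free of primes less than $z$ is regular. For this, iterate Buchstab's identity
\[
S(\mc A_d,w)=S(\mc A_d,z_0)-\sum_{z_0\le p<w}S(\mc A_{dp},p),
\]
stopping as soon as $dp\ge N_1$. At that point $dp<N_1z=N_2$, so Proposition \ref{typeII} applies.

Now write
\[
S(\mc A,\sqrt x)=S(\mc A,z)-\sum_{z\le p<N_1}S(\mc A_p,z)-\sum_{N_1\le p<\sqrt x}S(\mc A_p,p)+\sum_{z\le p_2<p_1<N_1}S(\mc A_{p_1p_2},p_2).
\]
The first two terms are regular. So is the third, by the two propositions, because the bound of Proposition \ref{P2} holds for $\mc B$ by \eqref{pnt}.

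In the last sum, the part with $N_1\le p_1p_2\le N_2$ is regular. So is the part with $p_1p_2<N_1\le p_1p_2z$ and $p_1p_2^2\le N_2$, since there
\[
S(\mc A_{p_1p_2},p_2)=S(\mc A_{p_1p_2},z)-\sum_{z\le p_3<p_2}S(\mc A_{p_1p_2p_3},p_3),\qquad N_1\le p_1p_2p_3\le N_2.
\]
We discard the remaining terms, which are nonnegative. Evaluating them for $\mc B$ by \eqref{pnt} gives
\[
S(\mc A,\sqrt x)\ge(1-I-O(\sigma))\frac x{2h\log x},\qquad I=\iint\omega\Big(\frac{1-\alpha-\beta}\beta\Big)\frac{d\alpha\,d\beta}{\alpha\beta^2}.
\]
Here $\omega$ is Buchstab's function. The integral is over two triangles, with vertices
\[
(\tfrac14,\tfrac14),\ (\tfrac38,\tfrac18),\ (\tfrac38,\tfrac38)\qquad\text{and}\qquad(\tfrac16,\tfrac16),\ (\tfrac3{16},\tfrac3{16}),\ (\tfrac14,\tfrac18).
\]

We use $\omega(u)\le1/u$ for $u\le2$, and $\omega(u)\le\frac23$ for $u\ge\frac32$. The part of the first triangle with $\beta\le\frac14$ contributes at most $\frac23(2\log3-4\log\frac32)<0.384$. The rest of it has area $1/128$ and integrand at most $32$. The second triangle has area $1/768$ and integrand at most $\frac23\cdot256$. So $I<0.384+\frac14+\frac29<0.86$. Only $O(1)$ of the ideals counted by $S(\mc A,\sqrt x)$ fail to be split primes, and the theorem follows for small $\sigma$.
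\end{proof}

\section{Proof of Proposition \ref{typeII}}\label{sec:II}

\subsection{A fourth moment}

\begin{lemma}\label{fourth}
Let $\alpha$ be a sifted weight with $M=HU$ and $H^\sigma\le U\le H^{1/4-\sigma}$. There are numbers $\mf m(D)$ such that
\[
\sum_m\alpha(m)r_{\mc C}(m)=\mf m(D)+O(UH^{-\eta})
\]
for all pairs $(D,\mc C)$ with $\mc C$ central, apart from $\lesssim H^{3-\sigma/2}/U$ exceptions.
\end{lemma}

\begin{proof}
Let $\mc V$ be the set of primitive vectors, up to sign, of Euclidean length at most $V=3(UH^\eta)^{1/2}$. For a central reduced form $Q$, our sum is $\sum_{v\in\mc V}\alpha(Q(v))$.

Apply Lemma \ref{rough} with $L=UH^{\sigma/4}$, and put $R=UH^{-\sigma/4}$. By \eqref{level} and partial summation, the terms $\gamma_qc_q$ with $q\le R$ contribute a quantity $\mf m(D)$ independent of the class, with error $\lesssim UH^{-\sigma/8}$.

Let $\phi\ge0$ be a fixed smooth compactly supported function on $\R^3$ with nonnegative Fourier transform, dilated by $H^{1+\eta}$. Choose it so that $\phi(Q)\ge1$ for central reduced forms. It suffices to show that each remaining part $f(Q)$ of the sum satisfies
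\begin{equation}\label{goal}
\sum_{Q\in\Z^3}\phi(Q)f(Q)^4\lesssim H^{3-\sigma/2}U^3.
\end{equation}

\emph{The part $f(Q)=\sum_v\alpha^\flat(Q(v))$.} By Newton's identities, $f^4$ is at most twice the sum over quadruples of distinct $v_i$, plus a quantity $\lesssim U^2$. The latter is acceptable.

Let $A(n)=\sum_m\alpha^\flat(m)\alpha^\flat(m+n)$ and $d_{ij}=\det(v_i,v_j)$. For distinct $v_i$, express each $\alpha^\flat(Q(v_i))$ by Fourier inversion. Since $\wh\phi\ge0$, we may apply $2|z_1z_2z_3z_4|\le|z_1z_2|^2+|z_3z_4|^2$ to the four transforms and invert again. Thus $\sum_Q\phi(Q)\prod_i\alpha^\flat(Q(v_i))$ is bounded by
\[
\sum_{Q(v_3)=Q(v_4)=0}\phi(Q)A(Q(v_1))A(Q(v_2))
\]
plus a symmetric term. The forms which occur are $Q(v)=k\det(v,v_3)\det(v,v_4)$ with $k\in\Z$. So this is
\[
\ll A(0)^2+\sum_{k\ne0}\big(A(kd_{13}d_{14})^2+A(kd_{23}d_{24})^2\big).
\]
Given $v_1$ and $d_{13}$, there are $O(V/|v_1|)$ choices of $v_3$, and likewise for $v_4$. Summing over the $v_i$ with the divisor bound, we get
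\[
\lesssim U^4M^2+U^2\sum_nA(n)^2\lesssim U^4M^2+U^2M^3/L^2\ll H^{3-\sigma/2}U^3.
\]

\emph{The terms with $q\sim L'$, where $R\le L'\le L$.} Put
\[
f_q(Q)=1_q(Q)\sum_{v\in\mc V}\gamma_q(Q(v))c_q(Q(v)).
\]
Here $1_q(Q)$ is the indicator of the condition that $p^2\nmid b^2-4ac$ whenever $p^2\mid q$. It equals $1$ on the forms of interest.

Expand the fourth power of $\sum_qf_q$. If some prime divides $q_1q_2q_3q_4$ exactly once, then $\prod_i1_{q_i}(Q)c_{q_i}(Q(v_i))$ has mean zero in $Q$. Its period is at most $L^4\le H^{1-3\sigma}$, while the other factors are smooth on the scale $H^{1-O(\eta)}$. These terms are therefore negligible.

For the other terms we use a pointwise bound. Let $l_q(Q)$ be the product of the primes which divide $q$ and all three coefficients of $Q$. If $1_q(Q)=1$ and $d\mid q$, then $Q$ has $O(X^\eps l_q(Q))$ zeros in $\mathbf P^1(\Z/d\Z)$. Each accounts for $O(1+V^2/d)$ vectors of $\mc V$. Hence $f_q(Q)\lesssim(1+U/q)\,l_q(Q)$.

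A prime $p$ divides all three coefficients with density $p^{-3}$. So the mean of $\prod_il_{q_i}(Q)$ is $O(X^\eps l)$, where $l$ is the product of the primes dividing all four $q_i$. For a given $l$, there are $O(X^\eps(L'/l)^2)$ quadruples with squarefull product. The fourth moment is thus
\[
\lesssim H^3L'^2(1+U/L')^4\ll H^3(L^2+U^4/R^2)\ll H^{3+\sigma/2}U^2.
\]
This gives \eqref{goal}, because $U\ge H^\sigma$.
\end{proof}

\subsection{Composition}

Let $\Phi_{\mc C}(M,w)$ be the sum of $r_{\mc C}(m)$ over $m\in(M/2,M]$ free of primes less than $w$. Let $\Phi(M,w)$ be its average over all classes.

Fix a dyadic range $d\sim N$ in Proposition \ref{typeII}, and put $U=x/NH$. Apply Lemma \ref{fourth} with $M\asymp HU$ and $w$ running over powers of $1+H^{-\eta}$, and with $W$ a majorant or a minorant of $1_{(1/2,1]}$ to accuracy $O(H^{-\eta})$. This involves $\lesssim1$ weights. By Markov's inequality, all but $O(XH^{-\sigma/4})$ values of $D$ have at most $H^{1-\eta}/U$ exceptional classes in total.

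For such $D$, average over the classes, using \eqref{triv} for the exceptional and the cuspidal ones. This shows that $\mf m(D)$ equals the class average up to $O(UH^{-\eta+\eps})$. Each sharp cutoff lies between two of our weights whose class averages differ by $O(UH^{-\eta+\eps})$. So every central class $\mc C'$ which is not exceptional satisfies
\begin{equation}\label{sharp}
\Phi_{\mc C'}(x/d,w)=\Phi(x/d,w)+O(UH^{-\eta+\eps})
\end{equation}
for all $d\sim N$ and $z_0\le w\le\sqrt x$.

A primitive ideal of norm $dm$ has a unique divisor $\mf d$ of norm $d$. Conversely, a product $\mf{dm}$ of primitive ideals is primitive unless $\bar{\mf p}\mid\mf m$ for some $\mf p\mid\mf d$. By \eqref{triv},
\[
S(\mc A_d,w)=\sum_{\mathrm N\mf d=d}\big(\Phi_{\mc C\mf d^{-1}}(x/d,w)+O(1+U/z_0)\big).
\]
The same holds for $\mc B$, with $\Phi$ on the right. It remains to count the $\mf d$ for which \eqref{sharp} is unavailable.

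Each class contains $O(1)$ of the ideals $\mf d$. So $\mc C\mf d^{-1}$ is exceptional for $O(H^{1-\eta}/U)$ of them. If $\mc C\mf d^{-1}$ is cuspidal, then $\mf d$ divides an ideal in $\mc C$ of norm at most $y=2NH^{1-\eta}$. Since $\mc C$ is central, it has $O(y/H+(y/a)^{1/2})=O(NH^{-\eta})$ such ideals, each with $O(X^\eps)$ divisors.

Each of these $\mf d$ contributes $O(U)$. The total error is $\ll X^\eps H^{-\eta}(H+NU)$. Summing over $N$ proves the proposition. \qed

\section{Proof of Proposition \ref{P2}}

For a function $\Gamma$ on $\R/\Z$ and a form $Q$, put
\[
\mc W_n(\Gamma)=\sum_{\substack{\nu\bmod n\\ n\mid Q(\nu,1)}}\Gamma\Big(\frac\nu n\Big),\qquad\mc R_k(\Gamma)=\frac1k\sum_{\nu\bmod k}c_k(Q(\nu,1))\Gamma\Big(\frac\nu k\Big).
\]
Put also $\Gamma^{(l)}(\theta)=l^{-1}\sum_{i\bmod l}\Gamma((\theta+i)/l)=\sum_j\wh\Gamma(lj)\e(j\theta)$. Then
\begin{equation}\label{inversion}
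\mc W_n(\Gamma)=\sum_{kl=n}\mc R_k(\Gamma^{(l)}),\qquad\mc R_k(\Gamma)=\sum_{dl=k}\mu(l)\mc W_d(\Gamma^{(l)}).
\end{equation}
The next result is proved in Section \ref{sec:weyl}.

\begin{proposition}\label{weyl}
There are $\vartheta>0$ and a nonzero smooth function $w\ge0$ supported in $[\frac12,2]$ with the following property. Put $\Delta=H^\vartheta$, and let $q\le\Delta$ and $H/\Delta\le K\le H\Delta$. Suppose that $|\Gamma|\le\Delta$, that $|\wh\Gamma(j)|\le\Delta H^{-1/2}$, and that $\wh\Gamma$ is supported on $H/\Delta\le|j|\le H\Delta$. Then, for all but $O(X/\Delta)$ of the $D\in\mc D$, every reduced form of discriminant $-D$ with $a\ge H/\Delta$ satisfies
\[
|\mc R(Q)|\le H/\Delta,\qquad\text{where}\quad\mc R(Q)=\sum_{q\mid k}w(k/K)\mc R_k(\Gamma).
\]
\end{proposition}

\subsection{A set to be sifted}

We must count primitive $v$ with $Q(v)=pp'\le x$, where $p\le p'$ are primes. The range of $p$ is covered by $O(\sigma\log x)$ intervals on which $w(p/N)\gg1$. It suffices to prove the bound $O(x/h\log^2x)$ for each $N$.

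Suppose that $a\sim A$. Then $|s|\le S=2(x/A)^{1/2}$, and we may take $0<t\le T=3(xA/X)^{1/2}$. Put $Y=\Delta^{1/8}$. We discard the $O(ST/Y)$ vectors with $t\le T/Y$.

Let $a_0$ be the product of the primes up to $(\log X)^{1/2}$ which divide $a$. There are $O(X^\eps)$ possible $a_0$, and $\varphi(a_0)/a_0\ll\varphi(a)/a$. Fix a Schwartz function $W\ge0$, with $W\ge1$ on $[-2,2]$ and $\wh W$ supported in $[-1,1]$.

Consider the quadruples $(n,\nu,t,m)$ with
\[
n\mid Q(\nu,1),\qquad T/Y<t\le T,\qquad(t,ma_0)=1,
\]
where $(\nu,m)$ is identified with $(\nu+n,m+t)$. Put $s=\nu t-nm$, and assign the weight $w(n/N)W(sN/nS)$. Say that a prime $\ell$ \emph{removes} the quadruple if $\ell\mid n$, or if $\ell\nmid t$ and $\ell\mid Q(s,t)/n$. Each vector to be counted gives a quadruple with $n=p$ and weight $\gg1$ which no small prime removes.

Let $q_1,q_2$ be squarefree with $[q_1,q_2]\le\Delta^{1/100}$. Impose the conditions $q_1\mid n$, $(q_2,t)=1$ and $nq_2\mid Q(s,t)$. We can then choose the representative with $q_2\mid m$, and $\nu$ becomes a root modulo $nq_2$. The total weight is therefore
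\begin{equation}\label{cong}
\sum_{q_1q_2\mid n}w\Big(\frac n{Nq_2}\Big)\mc W_n(\Gamma_W),\qquad\Gamma_W(\theta)=\sum_{T/Y<t\le T}\ \sum_{\substack{m\in\Z\\(t,mq_2a_0)=1}}W\Big(\frac{t\theta-m}{\epsilon_1}\Big),
\end{equation}
where $\epsilon_1=S/Nq_2$.

\subsection{Evaluating \eqref{cong}}

Write $W=W_0+W_1$. Here $\wh W_0(\xi)=\wh W(\xi)\chi(Y\xi)$, for a fixed bump function $\chi$ equal to $1$ on $[-1,1]$. Thus $W_0$ has total variation $O(1/Y)$, and $\int W_1=0$.

Let $W_*$ be either part. Let $dl=n\asymp Nq_2$, and let $\nu$ be a root modulo $d$. We claim that $\Gamma_{W_*}^{(l)}(\nu/d)$ equals a multiple of $\int W_*$, with error
\begin{equation}\label{pointwise}
\ll X^\eps\operatorname{Var}(W_*)/l\lambda(\nu).
\end{equation}
The minimum $\lambda(\nu)$ is taken for the box with sides $X^\eps SY$ and $T$.

To see this, detect $(t,m)=1$ by M\"obius inversion, writing $(t,m)=j(t',m')$ with $j\le T$. Detect $(t',q_2a_0)=1$ in the same way. As $i\bmod l$ and $m'$ vary, $m''=lm'-t'i$ runs over the multiples of $(t',l)$, each $(t',l)$ times. Moreover
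\[
(t',l)1_{(t',l)\mid m''}=\sum_{l_1l_2\mid(t',l)}l_1\mu(l_2)1_{l_1\mid m''}.
\]
We are left with sums of $W_*(s/n\epsilon_1)$ over sublattices of $jl_1\mc L_\nu$, with coefficients $\pm l_1/l$. Now \eqref{lattice} and partial summation give \eqref{pointwise}. For $W_*=W_0$ and $l=1$, the main term is
\[
\frac{\epsilon_1\wh W(0)(T-T/Y)}{\zeta(2)}\prod_{\ell\mid q_2a_0}\frac\ell{\ell+1}+O(\epsilon_1).
\]

For $W_1$ we use the first formula in \eqref{inversion}. In the terms with $l>Y^2$ we then use the second formula and \eqref{pointwise}. By \eqref{minima}, these terms and the error from $W_0$ together contribute
\begin{equation}\label{error}
\ll X^\eps\big((Nq_2ST/Y)^{1/2}+SY\big)\ll X^\eps H(q_2/Y)^{1/2}.
\end{equation}

For $l\le Y^2$ we use Proposition \ref{weyl}, with $K=Nq_2/l$ and $q=q_1q_2/(q_1q_2,l)$. We check its hypotheses. Counting primitive vectors gives $\Gamma_{W_1}\ll1+\epsilon_1T$. Also
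\[
\wh\Gamma_{W_1}(j)=\epsilon_1\sum_{\substack{T/Y<t\le T\\(t,q_2a_0)=1}}\frac{c_t(j)}t\wh W_1\Big(\frac{j\epsilon_1}t\Big).
\]
This is $O(X^\eps\epsilon_1)$, and it vanishes unless $T/\epsilon_1Y^2\le|j|\le T/\epsilon_1$. Since $\sigma$ and $\eta$ are small, $\epsilon_1H^{1/2}$ and $TH^{-1/2}$ lie between $\Delta^{-1/50}$ and $\Delta^{1/50}$. So $\Gamma_{W_1}^{(l)}$ is admissible.

These terms contribute $O(Y^2H/\Delta)$, which \eqref{error} absorbs. There are $O(\Delta^{1/2})$ choices of $N,A,a_0,q_1,q_2,l$, so we exclude only $O(X\Delta^{-1/2})$ discriminants.

\subsection{The sieve bound}

Let $\varrho_0(n)$ be the number of roots of $Q(\nu,1)$ modulo $n$, so that $\varrho_0(\ell)=1+\chi_D(\ell)-1_{\ell\mid a}$. Comparing its Dirichlet series with $\zeta(s)L(s,\chi_D)$, we get
\[
\sum_{q\mid n}w(n/y)\varrho_0(n)=\mf r\,g_0(q)y+O(X^\eps y^{1/2}),\qquad\mf r\asymp L(1,\chi_D)\frac{\varphi(a)}a.
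\]
Here $g_0$ is multiplicative, with $g_0(\ell)=\varrho_0(\ell)/\ell+O(\ell^{-2})$ and $g_0(\ell^2)\ll\ell^{-2}$.

By inclusion and exclusion in $q_1,q_2$, our sifting problem has total mass $\asymp\mf r\,ST\varphi(a_0)/a_0$, and a multiplicative density equal to $2\varrho_0(\ell)/\ell+O(\ell^{-2})$ at primes. By \eqref{error}, the remainders up to level $\Delta^{1/100}$ total $O(H\Delta^{-1/25})$.

Apply an upper bound sieve of dimension $4$, omitting a bounded number of the smallest primes. By \eqref{euler}, the surviving weight is
\[
\ll_\vartheta\mf r\,ST\,\frac{\varphi(a_0)}{a_0}\Big(\frac{a/\varphi(a)}{L(1,\chi_D)\log x}\Big)^2+H\Delta^{-1/25}\ll\frac x{h\log^2x}.
\]
This proves Proposition \ref{P2}. \qed

\section{Proof of Proposition \ref{weyl}}\label{sec:weyl}

In this section $A\lesssim B$ means $A\ll\Delta^{O(1)}B$, with an absolute exponent.

\subsection{Poincar\'e series}

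Fix $a$. For functions on $\mathrm{SL}_2(\R)\times\R^2$, with $\xi$ and $m$ row vectors, put
\[
(f|\gamma)(g,\xi)=f(\gamma g,\xi\gamma^{-1}),\qquad(f|[m])(g,\xi)=\e(a\det(m,\xi))f(g,\xi+m).
\]
These operators are unitary. They satisfy $[m]\gamma=\gamma[m\gamma]$ and $[m][m']=\e(a\det(m,m'))[m+m']$. So they define an action of $\Gamma_0(q)\ltimes\Z^2$.

Let $y=(y_1,y_2)$ be the bottom row of $g$, and put $u=g_{12}/y_2$ and $\zeta=u\xi_1+\xi_2$. The invariant measure is $du\,d\zeta\,dy\,d\xi_1$. We consider functions
\[
f=\Psi(y,\xi_1)\,\e(a\xi_1\zeta)\,F(u,\zeta),
\]
where $F$ is smooth on $(\R/\Z)^2$, and $\Psi$ is real, smooth and compactly supported in $y_2>0$, $|\xi_1|<\frac12$.

Write $n(r)=\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$. The operators $n(r)$ and $[0,r]$ translate the first and second arguments of $F$ by $r$. So we may form the Poincar\'e series $\sum_\gamma\sum_{\nu\in\Z}f|[\nu,0]\gamma$, where $\gamma$ runs over $n(\Z)\backslash\Gamma_0(q)$. Let $B_q(f,f')$ be the inner product of two such series on the quotient by $\Gamma_0(q)\ltimes\Z^2$.

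For a prime $p\nmid q$, the series of level $q$ is a sum of $p+1$ translates of the series of level $pq$. Two applications of Cauchy's inequality give
\begin{equation}\label{cauchy}
|B_q(f,f')|^2\le(p+1)B_{pq}(f,f)B_q(f',f').
\end{equation}

\begin{lemma}\label{unfold}
We have $B_q(f,f')=\int\Psi\Psi'\int F\overline{F'}+\sum_{k\ne0,\,q\mid k}I_k$, where
\begin{multline*}
I_k=\frac1{|k|}\iint\Omega(k,\rho,\zeta)\,\e\Big(-\frac{ak\zeta^2}\rho\Big)\sum_{\substack{d,\nu\bmod k\\(d,k)=1}}\e\Big(\frac{a\bar d\nu^2}k\Big)\\
\times F\Big(\frac{\bar d}k-\frac1{k\rho},\frac{\bar d\nu}k+\frac\zeta\rho\Big)\overline{F'}\Big(\frac{\rho-d}k,\frac\nu k+\zeta\Big)\,d\rho\,d\zeta
\end{multline*}
and $\Omega(k,\rho,\zeta)=\int\Psi(\rho y_1+k/y_2,\rho y_2,\rho\xi_1-k\zeta)\Psi'(y,\xi_1)\,dy\,d\xi_1$.
\end{lemma}

\begin{proof}
Unfold the second series. Among the terms with $\gamma=\pm1$, the support conditions leave only $\gamma=1$, $\nu=0$. If $\gamma$ has bottom row $(k,d)$ with $k\ne0$, put $w_k=\left(\begin{smallmatrix}0&-1/k\\k&0\end{smallmatrix}\right)$. The commutation rules give
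\[
[\nu,0]\gamma=\e(a\bar d\nu^2/k)\;n(\bar d/k)\,[0,\bar d\nu/k]\;w_k\;[0,-\nu/k]\,n(d/k).
\]
Summing $d$ and $\nu$ within residue classes modulo $k$ extends the integral to all $(u,\zeta)\in\R^2$. Move the last two operators onto $f'$. With $\rho=ku$, the element $w_k$ sends $(u,\zeta,y_1,y_2,\xi_1)$ to
\[
(-1/k\rho,\ \zeta/\rho,\ \rho y_1+k/y_2,\ \rho y_2,\ \rho\xi_1-k\zeta).
\]
The formula follows.
\end{proof}

\subsection{The choice of test functions}

Let $\psi,\psi'\ge0$ be bump functions supported within $\frac1{10}$ of $(1,1)$ and $(0,1)$ respectively. Let $\chi\ge0$ be a bump function on $[-1,1]$ with integral $1$. Let $E=\Delta^{10}$, and take
\[
\Psi=\psi\big(y/\sqrt{KE}\big)\chi(E\xi_1),\qquad\Psi'=\psi'\big(y\sqrt{E/K}\big)\chi(E^2\xi_1).
\]
The weight in the proposition is defined to be
\[
w(r)=\frac1r\int\psi(\rho y_1+r/y_2,\rho y_2)\psi'(y)\,dy\,d\rho.
\]

Let $\mc X$ be a set of reduced forms with the same $a\ge H/\Delta$, all having $|\mc R(Q)|>H/\Delta$. Choose $|\epsilon_Q|=1$ with $\epsilon_Q\mc R(Q)>0$, and take
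\[
F=\sum_{Q\in\mc X}\epsilon_Q\,\e(cu+b\zeta),\qquad F'=\overline{\Gamma(\zeta)}.
\]

In $B_q(f,f')$ the first term vanishes. The function $\Omega$ is supported on $k\asymp K$, $\rho\asymp E$ and $k\zeta\ll1/E$, and it satisfies $\iint\Omega\,d\rho\,d\zeta=E^{-3}w(k/K)$. The sum over $d$ equals $c_k(Q(\nu,1))$, and $\sum_\nu|c_k(Q(\nu,1))|\ll X^\eps k$.

The three phases $c/k\rho$, $b\zeta/\rho$ and $ak\zeta^2/\rho$ are $O(\Delta^2/E)$. By Bernstein's inequality, $\Gamma(\nu/k+\zeta)=\Gamma(\nu/k)+O(\Delta^3/E)$. Hence
\[
E^3B_q(f,f')=\sum_{Q\in\mc X}|\mc R(Q)|+O(|\mc X|H\Delta^5/E).
\]
Put $\mc N(a)=B_q(f',f')$. By \eqref{cauchy}, for each prime $p\nmid q$,
\begin{equation}\label{key}
|\mc X|^2H^2\lesssim p\,\mc N(a)B_{pq}(f,f).
\end{equation}

In $B_{pq}(f,f)$, the function $\Omega$ is $\lesssim H$, and is supported on $|k|\lesssim H$, $\rho\asymp1$ and $k\zeta\ll1$. For fixed $\rho,\zeta$, the shifts in $F$ only change the coefficients $\epsilon_Q$. Therefore
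\begin{equation}\label{self}
B_{pq}(f,f)\lesssim H|\mc X|+\sum_{\substack{0<|k|\lesssim H\\p\mid k}}\frac H{k^2}\sup_{|\alpha_Q|,|\beta_Q|\le1}\Big|\sum_{Q,Q'\in\mc X}\alpha_Q\beta_{Q'}\mc K_k(Q,Q')\Big|,
\end{equation}
where, for $Q'=(a,b',c')$,
\[
\mc K_k(Q,Q')=\sum_{\substack{d,\nu\bmod k\\(d,k)=1}}\e\Big(\frac{\bar dQ(\nu,1)+c'd-b'\nu}k\Big).
\]

\subsection{The norms $\mc N(a)$}

\begin{lemma}\label{norms}
We have $\sum_{a\le H}\mc N(a)^2\lesssim H^3$.
\end{lemma}

\begin{proof}
The first term in Lemma \ref{unfold} is $\lesssim H$. Now $\Omega$ is supported on $k\ll H$, $\rho\asymp1$ and $k\zeta\ll E^{-2}$. It is $O(H)$, and so are its derivatives in $\rho$ and $\log|k|$.

Expand the first copy of $F'$ in a Fourier series. The frequency $j$ gives the phase $\zeta(j-ak\zeta)/\rho$, and $|j-ak\zeta|\ge H/2\Delta$. So the integral over $\rho$ is negligible unless $|\zeta|\le\Delta^2/H$. In that range $ak\zeta^2\ll1$.

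Fix such $\rho,\zeta$. By Minkowski's inequality, it suffices to bound the mean square of sums over $k\ll H$, $q\mid k$, with bounded smooth weights in $\log a$ and $\log|k|$, of
\[
\mc T_k(a)=\frac1{|k|}\sum_{\substack{d,\nu\bmod k\\(d,k)=1}}\e(a\bar d\nu^2/k)\,\Gamma_1(\bar d\nu/k)\,\Gamma_2(\nu/k).
\]
Here $\Gamma_1,\Gamma_2$ are fixed translates of $\bar\Gamma,\Gamma$. We take $k>0$, the other sign being similar. Sorting by $l=(\nu,k)$ gives
\[
\mc T_k(a)=\sum_{ln=k}\ \sum_{\substack{i\mid l\\(i,n)=1}}\frac{\mu(i)}i\sum_{\substack{r\bmod n\\(r,n)=1}}\beta_n(r)\e\Big(\frac{alr}n\Big),\qquad\beta_n(r)=\frac1n\sum_{\nu_1\nu_2\equiv r\,(n)}\Gamma_1\Big(\frac{\nu_1}n\Big)\Gamma_2\Big(\frac{\nu_2}n\Big).
\]

Restrict to $l\sim L$ and $n\sim N$, where $LN\ll H$. Fix $i$ and the classes of $l,n$ modulo $q$, and separate the variables in the smooth weight by Mellin inversion. All this costs $\lesssim1$. Now apply Cauchy's inequality in $l$, the divisor bound for $al$, and the large sieve for the fractions $r/n$. The sum over $a$ of the squares is
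\begin{equation}\label{ls}
\lesssim L(HL+N^2)\,\mc E,\qquad\mc E=\sum_{n\sim N}\sum_{(r,n)=1}|\beta_n(r)|^2.
\end{equation}

Trivially $\mc E\lesssim N^2$. We also have $\mc E\lesssim H^2/N$. Indeed, let $u\bmod n$ have $(u,n)=j$, and write $u=ju'$ and $n=jn'$. Expanding $\Gamma_1$ and $\Gamma_2$ gives
\[
\sum_{r\bmod n}\beta_n(r)\e\Big(\frac{ur}n\Big)=j\sum_{m_1,m_2}\wh\Gamma_1(jm_1)\wh\Gamma_2(jm_2)\,\e\Big(-\frac{m_1m_2\bar u'}{n'}\Big).
\]
As a sum over $m=m_1m_2\ne0$, this has length $\lesssim H^2/j^2$ and coefficients $\lesssim j/H$. By the large sieve, its squares over all $u',n'$ add up to $\lesssim H^2/j^2$. Parseval modulo $n$ and summation over $j$ prove the claim.

So \eqref{ls} is $\lesssim HL^2N^2+H^2LN\ll H^3$.
\end{proof}

\subsection{A bilinear form in Sali\'e sums}

Put $P=H^{29/30}$.

\begin{lemma}\label{salie}
Let $\mc X_0$ be a set of at most $H$ reduced forms with the same $a$ and distinct $D\in\mc D$. There are a prime $p\sim P$ and a subset $\mc X$ with $|\mc X|\ge|\mc X_0|/4$ such that, for $0<|k'|<p$ and $|\alpha_Q|,|\beta_Q|\le1$,
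\[
\sum_{Q,Q'\in\mc X}\alpha_Q\beta_{Q'}\mc K_{pk'}(Q,Q')\ll k'^2pH^{19/10}.
\]
\end{lemma}

\begin{proof}
Call $b$ \emph{popular} if it is the middle coefficient of more than $H^{1/3}$ forms in $\mc X_0$. There are at most $H^{2/3}$ popular values. Put
\[
G(D_1,\dots,D_4)=\prod_{\pm}\big(\sqrt{D_1}\pm\sqrt{D_2}\pm\sqrt{D_3}\pm\sqrt{D_4}\big).
\]
This is a homogeneous polynomial in the $D_i$ with integer coefficients. Square roots of distinct squarefree numbers are linearly independent over $\Q$, so $G$ vanishes only when the $D_i$ are equal in pairs.

Let $E_1$ count the pairs of forms in $\mc X_0$ with $D\equiv D'\pmod p$. Let $E_2$ count the quadruples with unpopular $b_i$, with $b_1+b_2=b_3+b_4$, and with $p\mid G$. At most $H^{10/3}$ quadruples satisfy the first two conditions. A nonzero integer of size $H^{O(1)}$ has $O(1)$ prime factors $p\sim P$. By averaging, there is a prime $p\sim P$ with $p\nmid a$, dividing at most half of the $D$, for which
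\[
E_1\ll H^{2+\eps}/P,\qquad E_2\ll H^{10/3+\eps}/P.
\]
Choose $\mc X$ so that $(\frac Dp)$ is nonzero and constant on it. Then $D\equiv n_0y_Q^2\pmod p$ on $\mc X$, for a fixed $n_0$ and suitable residues $y_Q$.

The sum $\mc K_{pk'}$ factors into sums modulo $k'$ and modulo $p$. The former has at most $k'^2$ terms, each a function of $Q$ times a function of $Q'$. In the latter, complete the square in $\nu$. The Gauss sum leaves a Sali\'e sum in $d$. Its standard evaluation \cite[Chapter 12]{IK} shows that the sum modulo $p$ equals
\[
p\Big(\frac{-D'}p\Big)\sum_{y^2\equiv DD'\,(p)}\e\Big(\frac{\overline{2ak'}(bb'+y)}p\Big).
\]
Here $y\equiv\pm n_0y_Qy_{Q'}$. So it suffices to bound, for $p\nmid r_1r_2$,
\[
\sum_Q\Big|\sum_{Q'}\beta_{Q'}\e\Big(\frac{r_1bb'+r_2y_Qy_{Q'}}p\Big)\Big|.
\]

For each popular $b'$, use Cauchy's inequality and orthogonality in $y_Q$. A further use of Cauchy's inequality over $b'$ bounds these terms by $E_1p^{1/2}H^{1/3}$.

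Split the unpopular $b'$ into $O(H/P)$ intervals of length $P/4$. Within one interval, $b_1+b_2\equiv b_3+b_4\pmod p$ forces equality. Apply H\"older's inequality, and extend the fourth moment to all $(b,y_Q)$ modulo $p$. Each interval then contributes at most $E_1^{3/4}(p^2E_2)^{1/4}$.

The two totals are $O(H^{37/20+\eps})$ and $O(H^{113/60+\eps})$, and both are $O(H^{19/10})$.
\end{proof}

\subsection{Conclusion}

Suppose that more than $X/\Delta$ discriminants violate Proposition \ref{weyl}. Choose one offending form for each, and let $n_a$ of these forms have first coefficient $a$. Note that $a\le H$.

First take a prime $p\lesssim H$ so large that the sum over $k$ in \eqref{self} is empty. Then \eqref{key} gives $n_a\lesssim\mc N(a)$. By Lemma \ref{norms}, the $a$ with $\mc N(a)>H\Delta^C$ account for fewer than half of the forms, if $C$ is a large absolute constant. So some $a$ has $\mc N(a)\lesssim H$ and $n_a\ge H/2\Delta$.

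Apply Lemma \ref{salie} to $\lceil H/2\Delta\rceil$ forms with this $a$. From \eqref{key} and \eqref{self} we get
\[
H^4\lesssim PH\big(H^2+(H/P)^2H^{19/10}\big)\ll H^{4-1/30}.
\]
This is false when $\vartheta$ is sufficiently small and $X$ is large. The proof of Proposition \ref{weyl}, and with it that of Theorem \ref{main}, is complete. \qed

\end{document}
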